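\documentclass[onecolumn,11pt]{IEEEtran}
\usepackage{amsmath,amssymb,url}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{theorem}{Theorem}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Cs}{C_{\mathrm{s}}}
\newcommand{\ED}{E_{\mathrm{D}}}
\newcommand{\KD}{K_{\mathrm{D}}}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Locking of the Secret-Key Capacity and of the Distillable Entanglement}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Coupling proofs of the continuity of entropy rely on the fact that a label is worth no more than its own entropy. This paper shows that this fails, by an unbounded amount, for three basic rates defined through two-way public communication: the secret-key capacity of discrete random variables, the distillable entanglement, and the distillable key of a quantum state. Each can drop by an arbitrarily large amount when one party loses a single classical bit. Moreover, the loss of a label of arbitrarily small entropy can turn an arbitrarily large rate into an arbitrarily small one. This answers both parts of Problem~25 in the list of Open Quantum Problems. The converse bounds hold for protocols with any number of rounds acting jointly on any number of copies.
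\end{abstract}

\section{Introduction}
\label{sec:intro}

How much can an information measure change when the data are slightly modified? For the entropy, there are sharp answers in terms of the total variation distance \cite{Zhang}, and in terms of the local and total variation distances together \cite{Sason,JD}. Sharp bounds are also available for the classical and quantum conditional entropies \cite{AS,Berta}.

Sason's proof in \cite{Sason} uses a maximal coupling with a binary label, which indicates whether the two coupled variables agree. The entropies are compared given the label, and the label is then removed at the price of its entropy. The same last step appears in the Alicki--Fannes--Winter method \cite{Winter}. Such bounds are largely used to control capacities, so it is natural to ask whether this step is valid for the capacities themselves. The question is hardest when two-way communication is allowed, since no single-letter formulas are then known.

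We first define the three rates that are studied here.

\begin{definition}[\cite{Maurer,AC}]
Let $X,Y,Z$ take values in finite sets. Alice, Bob and Eve observe, respectively, the components of $n$ i.i.d.\ copies of $(X,Y,Z)$. Alice and Bob use private randomness and exchange any finite number of public messages, with transcript $F$. They then output keys $S_A,S_B\in\{1,\dots,M\}$. As $n\to\infty$, the law of $(S_A,S_B,F,Z^n)$ must approach, in total variation, a law in which $S_A=S_B$ is uniform and independent of $(F,Z^n)$. The {\em secret-key capacity} $\Cs(X;Y\|Z)$ is the supremum of the achievable rates $\frac1n\log M$.
\end{definition}

\begin{definition}[\cite{BDSW,DW}]
Let $\rho$ be a finite-dimensional state shared by Alice and Bob. Its {\em distillable entanglement} $\ED(\rho)$ is the supremum of the rates at which Bell pairs can be obtained from $\rho^{\otimes n}$, with vanishing error, by local operations and two-way classical communication (LOCC). Its {\em distillable key} $\KD(\rho)$ is defined like $\Cs$, using local quantum operations and the trace distance, with Eve holding a purification of $\rho^{\otimes n}$ and the transcript. One has $\ED\le\KD$.
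\end{definition}

\begin{definition}
A quantity is {\em lockable} if it can decrease by an arbitrarily large amount when Alice discards one bit or one qubit.
\end{definition}

Locking is known for the accessible information \cite{DHLST}, the entanglement cost and the logarithmic negativity \cite{HHHO}, and the squashed entanglement \cite{CW}. Several results on distillation point in the opposite direction. Giving a bit to Eve lowers $\Cs$ by at most one bit \cite{RW}. The relative entropy of entanglement, a standard upper bound on $\ED$ and $\KD$, is not lockable \cite{HHHO}, and neither is $\KD$ on irreducible private states \cite{HSKSY}. Whether the two-way distillable entanglement and secret-key rate are lockable is Problem~25 in \cite{OQP}, and it goes back to \cite{HHHO,CW}. The asymptotic continuity of $\ED$ was recently proved in \cite{SS}. That bound involves the dimension of the whole system, so it does not decide the locking question.

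The main result of this work is that all three rates are lockable. In both of our constructions there are $N$ mutually incompatible ways of extracting $m$ bits, and a label $K\in\{1,\dots,N\}$ tells which one works. Guessing the label yields about $m/N$ bits per copy. The difficulty is to show that no collective interactive protocol does substantially better.

Section~\ref{sec:known} recalls a known upper bound on $\Cs$. Sections~\ref{sec:classical} and~\ref{sec:quantum}, which are independent of each other, treat discrete random variables and quantum states. Section~\ref{sec:examples} gives examples and a consequence for continuity bounds, and Section~\ref{sec:summary} concludes. Logarithms are to the base~2, and $h$ is the binary entropy function.

\section{A Known Upper Bound on the Secret-Key Capacity}
\label{sec:known}

The next bound, due to Gohari and Anantharam \cite{GA}, compares Eve with a fictitious eavesdropper $J$. We include its short proof.

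\begin{theorem}
\label{thm:GA}
Let $W=(X,Y)$, and let $J$ be the output of any finite channel with input $W$. Then
\begin{equation}
\Cs(X;Y\|Z)\le I(X;Y|J)+\sup\bigl[I(U;J|V)-I(U;Z|V)\bigr],
\label{eq:GA}
\end{equation}
where the supremum is over finite-valued $U,V$ such that $(U,V)-W-(Z,J)$ is a Markov chain.
\end{theorem}

\begin{IEEEproof}
Generate $J^n$ from $W^n$ memorylessly. By secrecy and the continuity of entropy,
\[
\log M-o(n)\le H(S_A|F,Z^n)=H(S_A|F,J^n)+I(S_A;J^n|F)-I(S_A;Z^n|F).
\]
Public discussion does not increase the conditional mutual information \cite{Maurer,AC}. Together with Fano's inequality, this gives
\[
H(S_A|F,J^n)\le I(S_A;S_B|F,J^n)+o(n)\le nI(X;Y|J)+o(n).
\]
By the identity in \cite[Lemma~17.12]{CK}, the remaining difference equals $\sum_i[I(S_A;J_i|V_i)-I(S_A;Z_i|V_i)]$, where $V_i=(F,J^{i-1},Z_{i+1}^n)$. Each $(S_A,V_i)-W_i-(Z_i,J_i)$ is a Markov chain.
\end{IEEEproof}

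\section{Locking of the Secret-Key Capacity of Discrete Random Variables}
\label{sec:classical}

\begin{theorem}
\label{thm:classical}
For all integers $m\ge1$ and $N\ge2$, there are finite-valued random variables $X,Y,Z,K$, with $K$ uniform on $\{1,\dots,N\}$, such that $\Cs(XK;Y\|Z)=m$ and
\begin{equation}
\frac mN\le \Cs(X;Y\|Z)\le\frac mN+\log N+5.
\label{eq:classical}
\end{equation}
\end{theorem}

\begin{remark}
In our construction, $K$ is independent of $(X,Y)$ and is known to Eve. It therefore carries neither correlation nor secrecy of its own. Given $K$, one message from Alice produces a perfect $m$-bit key from a single copy.
\end{remark}

We describe the source, and then prove the theorem with the aid of three lemmas. Let
\[
q=2^m,\qquad \beta=\frac1{8N^2q^4},\qquad \lambda^2=\frac\beta q,
\]
and choose an integer $\ell$ such that $\bigl(\frac{1+q^{-1/2}}2\bigr)^\ell\le\lambda^2$. For $k=1,\dots,N$, let $u_k,v_k\in\F_q^\ell$ and $s_k\in\F_q$ be independent and uniform, and let $t_k=\langle u_k,v_k\rangle-s_k$. Set
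\[
X=(u_k,s_k)_{k=1}^N,\qquad Y=(v_k,t_k)_{k=1}^N.
\]
We identify $W=(X,Y)$ with $(u_k,v_k,s_k)_{k=1}^N$. Its law $P$ is uniform on its alphabet $\Omega$.

Let $W^{(k)}$ consist of all the components of $W$ other than $u_k$ and $s_k$. For each $(k,u,s)$, let $\Pi_{k,u,s}$ be a permutation of the alphabet of $W^{(k)}$, to be chosen in Lemma~\ref{lem:lists}. With $K$ uniform and independent of $W$, define
\begin{equation}
Z_k=\bigl(u_k,\ \Pi_{k,u_k,s_k}(W^{(k)})\bigr),\qquad Z=(K,Z_K).
\label{eq:Z}
\end{equation}
A level set of $Z_k$ in $\Omega$ is called a {\em $k$-fiber}. It has exactly $q$ points, one for each value of $s_k$.

Thus Eve holds $u_K$, and an encryption of the other data under the short key $s_K$. Announcing $u_K$ tells her nothing. Announcing a different $u_k$ supplies known plaintext, which exposes the key as in Shannon's analysis of the unicity distance \cite{Shannon}. The first lemma, proved by a standard union bound for expanders, extends this observation to every announcement that confines $W$ to a small set.

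\begin{lemma}
\label{lem:lists}
The permutations can be chosen so that the following holds for every $\mathcal A\subset\Omega$ with $|\mathcal A|\le\beta|\Omega|$. Each fiber can be given a list of at most $2N$ points, such that every $w\in\mathcal A$ is on the list of its $k$-fiber for all but at most one value of $k$.
\end{lemma}

\begin{IEEEproof}
Choose the permutations independently and uniformly. Each $Z_k$ has $n_0=|\Omega|/q$ values. Fix $k\ne l$, an integer $1\le t\le\beta|\Omega|$, and sets $\mathcal B,\mathcal B'$ of $t$ values of $Z_k$ and $Z_l$, respectively. Call $w$ a {\em hit} if $Z_k(w)\in\mathcal B$ and $Z_l(w)\in\mathcal B'$.

Among the values of $Z_k$ with first component $u$, let $\alpha(u)$ be the fraction that lie in $\mathcal B$. Define $\alpha'$ similarly for $\mathcal B'$, and put $p_w=\alpha(u_k)\alpha'(u_l)$. A random permutation samples without replacement, so distinct points $w_1,\dots,w_r$ are all hits with probability at most $\prod_ip_{w_i}$. Since $u_k$ and $u_l$ are independent under $P$,
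\[
\sum_wp_w=|\Omega|(t/n_0)^2=qt^2/n_0.
\]
The probability of at least $3t$ hits is therefore at most $(qt^2/n_0)^{3t}/(3t)!\le(qt/n_0)^{3t}$. There are at most $(en_0/t)^{2t}$ choices of $(\mathcal B,\mathcal B')$, and the product of these two bounds is $(e^2q^3t/n_0)^t\le N^{-2t}$. Since $\binom N2\sum_{t\ge1}N^{-2t}<1$, we can fix permutations for which there are always fewer than $3t$ hits.

Now fix $k\neq l$ and a nonempty $\mathcal A'\subseteq\mathcal A$. Count the $k$-fibers and the $l$-fibers that meet $\mathcal A'$, and let $t$ be the larger count. Then $t\le\beta|\Omega|$, so $|\mathcal A'|<3t$. Hence some fiber of one of these two types meets $\mathcal A'$ in one or two points. Put these points on its list and delete them from $\mathcal A'$. Starting from $\mathcal A'=\mathcal A$, repeat until no point remains. Each fiber receives at most two points, and each point is listed by its $k$-fiber or by its $l$-fiber.

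Carry this out for every pair $\{k,l\}$. The lists then have at most $2(N-1)$ points, and no point of $\mathcal A$ is missed by two of its fibers.
\end{IEEEproof}

The fictitious eavesdropper is constructed next. It makes $X$ and $Y$ conditionally independent, although its maximal correlation with $W$ is at most $\lambda$.

\begin{lemma}
\label{lem:J}
There is a finite channel from $W$ to $J$ such that $I(X;Y|J)=0$ and, for all real functions $a,b$ on $\Omega$,
\begin{equation}
\E[a(W)b(W')]\le\E[a(W)]\,\E[b(W)]+\lambda^2\|a\|_2\|b\|_2.
\label{eq:mixing}
\end{equation}
Here $W$ and $W'$ are conditionally i.i.d.\ given $J$, and the norms are those of $L^2(P)$.
\end{lemma}

\begin{IEEEproof}
For \eqref{eq:mixing}, it suffices that the positive semidefinite operator $\mathcal Kf=\E[\E[f(W)|J]\,|\,W]$ have norm at most $\lambda^2$ on functions of mean zero. We treat one triple $(u,v,s)$. Using the channel independently on the $N$ triples replaces $\mathcal K$ by $\mathcal K^{\otimes N}$, which preserves both assertions.

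Choose $G\in\mathrm{GL}_\ell(\F_q)$ and $\mathcal I\subseteq\{1,\dots,\ell\}$ uniformly and independently. Put $u'=Gu$ and $v'=G^{-\mathsf T}v$, so that $\langle u',v'\rangle=\langle u,v\rangle$, and let
\[
J=\Bigl(G,\ \mathcal I,\ u'_{\mathcal I^c},\ v'_{\mathcal I},\ s-\sum_{i\in\mathcal I}u_i'v_i'\Bigr).
\]
Given $J$, the vectors $u'_{\mathcal I}$ and $v'_{\mathcal I^c}$ are independent. The first determines $(u,s)$ and the second determines $(v,t)$. Hence $I(X;Y|J)=0$.

The operator $\mathcal K$ is the average over $(G,\mathcal I)$ of the orthogonal projection onto functions of the last three entries of $J$. Let $\chi$ be a nontrivial additive character of $\F_q$. These projections preserve the orthogonal decomposition of $L^2$ into the spaces $\mathcal H_c=\{\chi(cs)g(u,v)\}$, $c\in\F_q$.

{\em Case 1: $c\ne0$.} On functions of $(x,y)\in\F_q^2$, let $\mathcal P_1$ project onto $\{\chi(-cxy)g(y)\}$, and let $\mathcal P_2$ project onto $\{g(x)\}$. For fixed $G$, the average over $\mathcal I$ acts on $\mathcal H_c$, in the coordinates $(u',v')$, as $\bigl(\frac12(\mathcal P_1+\mathcal P_2)\bigr)^{\otimes\ell}$. Taking $g$ to be normalized point indicators gives orthonormal bases of the two ranges. Their inner products form the matrix $(\chi(-cxy)/q)_{x,y}$, whose norm is $q^{-1/2}$. Thus
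\[
\|\mathcal P_1+\mathcal P_2\|\le1+\|\mathcal P_1\mathcal P_2\|=1+q^{-1/2},
\]
and $\mathcal K$ has norm at most $\lambda^2$ on $\mathcal H_c$.

{\em Case 2: $c=0$.} The character $\chi(\langle\xi,u\rangle+\langle\zeta,v\rangle)$ is an eigenfunction of $\mathcal K$. Its eigenvalue is the probability that $G^{-\mathsf T}\xi$ vanishes on $\mathcal I$ and $G\zeta$ vanishes on $\mathcal I^c$. For $(\xi,\zeta)\ne0$, this is at most $\E[q^{-|\mathcal I|}]=\bigl(\frac{1+1/q}2\bigr)^\ell\le\lambda^2$.
\end{IEEEproof}

\begin{lemma}
\label{lem:div}
Let $Q$ be any law on $\Omega$, and let $f=Q/P$. The laws $Q_J,P_J$ at the output of the channel in Lemma~\ref{lem:J} satisfy
\[
D(Q_J\|P_J)\le\E_Q\log\bigl(1+\lambda^2f(W)\bigr)+\log(2e).
\]
\end{lemma}

\begin{IEEEproof}
Define
\[
\bar f(j)=\E_P[f(W')|J=j],\qquad f_-(w,j)=\E_P\bigl[f(W')\one\{f(W')\le f(w)\}\,\big|\,J=j\bigr].
\]
Then $D(Q_J\|P_J)=\E_Q\log\bar f(J)$. Under $Q$ and given $J=j$, the ratio $f_-(W,j)/\bar f(j)$ is the distribution function of $f(W)$ evaluated at $f(W)$. It stochastically dominates a uniform variable on $[0,1]$, so
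\begin{equation}
D(Q_J\|P_J)\le\E_Q\log f_-(W,J)+\log e.
\label{eq:rank}
\end{equation}
Put $\psi=f/(1+\lambda^2f)$, so that $\E_P\psi\le1$ and $\psi\le\lambda^{-2}$. Applying \eqref{eq:mixing} with $a=\psi\one\{f>t\}$ and $b=\one\{f>t\}$ gives
\begin{align*}
\E_Q\frac{f_-(W,J)}{1+\lambda^2f(W)}
&\le\E_P\bigl[\psi(W)\min\{f(W),f(W')\}\bigr]\\
&=\int_0^\infty\E_P\bigl[\psi(W)\one\{f(W)>t\}\one\{f(W')>t\}\bigr]\,dt\\
&\le\int_0^\infty2P(f>t)\,dt=2.
\end{align*}
The lemma follows from \eqref{eq:rank} and Jensen's inequality.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:classical}]
If Alice knows $K$, she announces $(K,u_K)$, and Bob computes $s_K=\langle u_K,v_K\rangle-t_K$. The announcement is a function of $Z$, and $s_K$ is uniform given $Z$. Since also $I(XK;Y|Z)\le H(W|Z)=m$, we get $\Cs(XK;Y\|Z)=m$.

Without $K$, Alice can announce $u_1$. Privacy amplification applied to $s_1$ then achieves the rate $H(s_1|u_1,Z)\ge m/N$ \cite{AC}.

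For the upper bound, apply Theorem~\ref{thm:GA} with $J$ from Lemma~\ref{lem:J}. Fix $(U,V)$ as in \eqref{eq:GA}, and define the bit
\[
B=\one\bigl\{P_{W|V}(W|V)>P(W)/\beta\bigr\}.
\]
Conditioning on a bit changes a mutual information by at most~1, so
\begin{equation}
I(U;J|V)-I(U;Z|V)\le2+I(U;J|V,B)-I(U;Z|V,B).
\label{eq:split}
\end{equation}
Since $(U,V,B)-W-(Z,J)$ is a Markov chain, conditioning on $(V,B)$ does not change the channels from $W$ to $Z$ and $J$. In particular, $K$ remains uniform and independent of $W$. In the two cases below, $Q$ is the conditional joint law, and all quantities are computed under $Q$.

{\em Case 1: $V=v$ and $B=1$.} Here $W$ lies in a set of fewer than $\beta|\Omega|$ points. By Lemma~\ref{lem:lists}, with probability at least $1-1/N$ it belongs to a list of at most $2N$ points determined by $Z$. Otherwise, it is one of the $q$ points of the fiber. Hence
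\begin{equation}
I(U;J)-I(U;Z)\le I(U;W|Z)\le H(W|Z)\le1+\log(2N)+\frac mN.
\label{eq:case1}
\end{equation}

{\em Case 2: $V=v$ and $B=0$.} Let $\theta=\pr(B=0|V=v)$, so that $Q(w)\le P(w)/(\beta\theta)$. Put
\[
\iota=\frac{Q(W|U)}{Q(W)}=\frac{Q(U|W)}{Q(U)}.
\]
Apply Lemma~\ref{lem:div} to each law $Q_{W|U=u}$. Since $\lambda^2=\beta/q$,
\begin{equation}
I(U;J)\le\E\,D(Q_{J|U}\|P_J)\le\E\log\Bigl(1+\frac\iota q\Bigr)+\log\frac{2e}\theta.
\label{eq:Jside}
\end{equation}
On the other hand,
\[
\frac{Q(U|W)}{Q(U|Z)}=\frac{Q(W|U,Z)}{Q(W|Z)}\le\frac1{Q(W|Z)},
\]
and the last expression has mean at most $q$, the size of a fiber. Also $\E[Q(U)/Q(U|Z)]\le1$. Consequently,
\[
\E\Bigl[\Bigl(1+\frac\iota q\Bigr)\frac{Q(U)}{Q(U|Z)}\Bigr]\le2.
\]
Jensen's inequality gives $\E\log(1+\iota/q)\le I(U;Z)+1$. With \eqref{eq:Jside}, this yields
\begin{equation}
I(U;J)-I(U;Z)\le\log(4e)+\log\frac1\theta.
\label{eq:case2}
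\end{equation}

Finally, average \eqref{eq:case1} and \eqref{eq:case2} over $(V,B)$, using $\theta\log\frac1\theta<0.54$ and $\log(4e)<\log N+2.45$. The right side of \eqref{eq:split} is then at most $m/N+\log N+5$.
\end{IEEEproof}

\section{Locking of the Distillable Entanglement and the Distillable Key}
\label{sec:quantum}

\begin{theorem}
\label{thm:quantum}
For all integers $m\ge1$ and $N\ge2$, there are states $\rho_1,\dots,\rho_N$ on a finite-dimensional bipartite system with the following property. Let
\[
\hat\rho=\frac1N\sum_{k=1}^N|k\rangle\langle k|\otimes\rho_k,\qquad\rho=\frac1N\sum_{k=1}^N\rho_k,
\]
where the first register of $\hat\rho$ belongs to Alice. Then $\KD(\hat\rho)\ge\ED(\hat\rho)\ge m-1$, whereas
\begin{equation}
\ED(\rho)\le\frac{m+\log N+2}N,\qquad\KD(\rho)\le\frac{2m+\log N+1}N.
\label{eq:quantum}
\end{equation}
\end{theorem}

\begin{remark}
The proof shows that the first bound in \eqref{eq:quantum} also holds for the PPT operations of Rains \cite{Rains}, and that the second holds even if Eve sees only the transcript.
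\end{remark}

The idea is to encrypt $m$ Bell pairs by a random Pauli operator, and to store the key in slot $k$ of a memory with $N$ slots. Any one slot can be read by LOCC, but correlations between different slots are almost invisible. The state $\rho$ then resembles a state in which all the slots hold the key with probability $1/N$, and none holds it otherwise.

The memory is related to the one-time memories of \cite{Liu}. It hides data through a small partial transpose, as in \cite{EW}, and it passes from bits to strings by a parity arrangement in the spirit of \cite{BCS}. Resemblance on one copy does not by itself bound an asymptotic rate, and we bridge this gap by the three-circles theorem. Analytic interpolation was used earlier by Lami \cite{Lami} to separate the PPT distillable entanglement from the regularized Rains bound; see also \cite{BP}.

Let $\Gamma$ denote the partial transpose on Bob's side. On a bipartite system of total dimension $d$, let $\pi=\one/d$ and $\|X\|_*=d\|X\|_\infty$. Since $\Gamma$ preserves the Hilbert--Schmidt norm,
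\begin{equation}
\|X\|_1\le\|X\|_*,\qquad\|X^\Gamma\|_1\le\sqrt d\,\|X\|_2\le\|X\|_*.
\label{eq:norms}
\end{equation}
These norms are multiplicative under tensor products. We begin with the converse. It is essential there that $\delta$ does not depend on the dimension.

\begin{lemma}
\label{lem:converse}
Let $0<p<1$, $1\le L\le C$ and $r>p\log L$. There is a $\delta=\delta(p,L,C,r)>0$ with the following property. Suppose that $\rho=(1-p)\pi+p\tilde\omega$ and $\omega$ are states, and that $\omega^0$ is an operator such that
\[
\|\omega\|_*,\ \|\tilde\omega\|_*,\ \|\omega^0\|_*\le C,\qquad
\|(\omega-\omega^0)^\Gamma\|_1,\ \|(\tilde\omega-\omega^0)^\Gamma\|_1\le\delta.
\]
The operators $\tilde\omega$ and $\omega^0$ need not be positive.
\begin{enumerate}
\item[(a)] If $\|(\omega^0)^\Gamma\|_1\le L$, then $\ED(\rho)\le r$.
\item[(b)] If $\|\omega^0\|_*\le L$, then $\KD(\rho)\le r$.
\end{enumerate}
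\end{lemma}

\begin{IEEEproof}
Suppose that the rate in question exceeds $r$.

{\em Step 1: reduction to a test.} We claim that, for arbitrarily large $n$, there is an operator $T$ with
\begin{equation}
0\le T\le\one,\qquad\|T^\Gamma\|_\infty\le1,\qquad\Tr T\rho^{\otimes n}\ge\tfrac12,
\label{eq:test}
\end{equation}
which also satisfies $\|T^\Gamma\|_\infty\le2^{-nr}$ in case (a), and $\Tr T\pi^{\otimes n}\le2^{-nr}$ in case (b).

In case (a) we follow \cite{Rains}. Take $T=\Lambda^\dagger(\Phi)$, where $\Lambda$ is the protocol and $\Phi$ is the maximally entangled target, of Schmidt rank $M\ge2^{nr}$. The map $\Gamma\Lambda\Gamma$ is a channel, so $\|T^\Gamma\|_\infty\le\|\Phi^\Gamma\|_\infty=1/M$.

In case (b) we follow \cite{TW}. Let the key size be $M\ge4\cdot2^{nr}$, and let $Q$ be the law of $(F,S_A,S_B)$ when the protocol is run on $\pi^{\otimes n}$. Let $T$ be the measurement operator of the event
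\[
S_A=S_B\quad\text{and}\quad Q(S_A|F)\le4/M.
\]
The operator of each outcome $(F,S_A,S_B)$ is a tensor product of two positive operators. Hence $0\le T^\Gamma\le\one$, and the two keys are conditionally independent given $F$ under $Q$. The latter gives $\Tr T\pi^{\otimes n}\le4/M$. For each transcript, the second condition excludes at most $M/4$ key values, so $\Tr T\rho^{\otimes n}\ge\frac34-o(1)$. This proves the claim.

{\em Step 2: interpolation.} Let $c>0$ and $0<\eta<1<1/\delta$. Suppose that a polynomial $g$ satisfies $|g|\le2^{-cn}$ on $|z|=\eta$, and $|g|\le(C+3)^n$ on $|z|=1/\delta$. Hadamard's three-circles theorem gives
\[
\log|g(1)|\le-(1-\vartheta)cn+\vartheta n\log(C+3),\qquad
\vartheta=\frac{\log(1/\eta)}{\log(1/(\eta\delta))}.
\]
If $\delta$ is small enough in terms of $c,\eta,C$ alone, it follows that
\begin{equation}
|g(1)|\le2^{-cn/2}.
\label{eq:circles}
\end{equation}

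{\em Step 3: terms with few nontrivial factors.} Choose $\gamma,\eta\in(0,1)$ such that
\[
c:=r-(p+\gamma)\log(L+4C\eta)>0,
\]
and take $\delta\le\eta$. For $z\in\mathbb C$ and $\mathcal I\subseteq\{1,\dots,n\}$, define
\[
\omega_z=(1-z)\omega+z\tilde\omega,\qquad
\phi_{\mathcal I}(X)=\Tr T\bigl(X^{\otimes\mathcal I}\otimes\pi^{\otimes\mathcal I^c}\bigr).
\]
We show that
\begin{equation}
|\phi_{\mathcal I}(\omega_z)|\le2^{-cn/2}\qquad\text{if }|z|\le1\text{ and }|\mathcal I|\le(p+\gamma)n.
\label{eq:few}
\end{equation}
The operator $\Delta=\omega_z-\omega^0$ satisfies $\|\Delta^\Gamma\|_1\le3\delta$ and $\|\Delta\|_*\le4C$. In case (a), we get directly $|\phi_{\mathcal I}(\omega_z)|\le2^{-nr}(L+3\delta)^{|\mathcal I|}\le2^{-cn}$.

In case (b), consider the polynomial $g(y)=\phi_{\mathcal I}(\omega^0+y\Delta)$. For $|y|=\eta$, the inequality $|\Tr TX|\le\|X\|_*\Tr T\pi^{\otimes n}$ gives
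\[
|g(y)|\le2^{-nr}(L+4C\eta)^{|\mathcal I|}\le2^{-cn}.
\]
For $|y|=1/\delta$, the inequality $|\Tr TX|\le\|X^\Gamma\|_1$ and \eqref{eq:norms} give $|g(y)|\le(C+3)^n$. Now \eqref{eq:circles} proves \eqref{eq:few}.

{\em Step 4: passing from $\omega$ to $\tilde\omega$.} Consider the polynomial
\[
f(z)=\Tr T\bigl((1-p)\pi+p\omega_z\bigr)^{\otimes n}
=\sum_{\mathcal I}p^{|\mathcal I|}(1-p)^{n-|\mathcal I|}\phi_{\mathcal I}(\omega_z).
\]
Let $\eta'=\gamma^2/(2C)$. Because $\omega$ is a state, $\|\omega_z\|_1\le1+2C\eta'\le e^{\gamma^2}$ for $|z|=\eta'$. Thus $|\phi_{\mathcal I}(\omega_z)|\le e^{\gamma^2n}$ for every $\mathcal I$. By Hoeffding's inequality, the sets with $|\mathcal I|>(p+\gamma)n$ have total weight at most $e^{-2\gamma^2n}$. Together with \eqref{eq:few}, this shows that for large $n$,
\[
|f(z)|\le2^{-cn/2}+e^{-\gamma^2n}\le2^{-c'n}\qquad(|z|=\eta'),
\]
where $c'=\frac14\min\{c,\gamma^2\}$. For $|z|=1/\delta$ we have $\|\omega_z^\Gamma\|_1\le C+2$, so $|f(z)|\le(C+3)^n$. Take $\delta$ small enough for Step~2 to apply also to $(c',\eta')$. Then $\Tr T\rho^{\otimes n}=f(1)\le2^{-c'n/2}$, which contradicts \eqref{eq:test}.
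\end{IEEEproof}

The next lemma gives one cell of the memory. It stores two signs, either of which can be read. Up to an error with a small partial transpose, its state has no term that depends on their product.

\begin{lemma}
\label{lem:cell}
Let $\kappa\ge2$ and $\ell\ge1$ be integers. On a bipartite system of some total dimension $D$, there are traceless Hermitian unitaries $R_1,R_2$ and states $\tau_{ab}$, $a,b\in\{\pm1\}$, with the following properties.
\begin{enumerate}
\item[(i)] Each $R_i$ can be measured by LOCC, and $R_i^\Gamma=R_i$.
\item[(ii)] $\Tr\tau_{ab}R_1=a$ and $\Tr\tau_{ab}R_2=(1-1/\kappa)b$.
\item[(iii)] $\|\tau_{ab}\|_*\le2\kappa$ and $\|(\tau_{ab}-\tau^0_{ab})^\Gamma\|_1\le2\kappa\,3^{-\ell/2}$, where
\begin{equation}
\tau^0_{ab}=\frac1D\Bigl(\one+aR_1+\Bigl(1-\frac1\kappa\Bigr)bR_2\Bigr).
\label{eq:tau0}
\end{equation}
\end{enumerate}
\end{lemma}

\begin{IEEEproof}
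Let $\mathbb G=\mathbb Z_\nu^\ell$ with $\nu=(2\kappa)!$. Alice and Bob each hold a register with basis indexed by $\mathbb G$. Define two involutions by
\[
\Sigma_1|x,y\rangle=|x,2x-y\rangle,\qquad\Sigma_2|x,y\rangle=|2y-x,y\rangle.
\]
Alice also holds the regular representation of the dihedral group of order $4\kappa$, with generating reflections $r_1,r_2$. Put $R_i=\Sigma_i\otimes r_i$, so that $D=4\kappa|\mathbb G|^2$. The extra register ensures that every alternating word in $R_1,R_2$ of length between $1$ and $2\kappa$ is traceless.

To measure $R_1$, Alice measures $x$ and $r_1$ and announces the results. Bob measures the reflection $y\mapsto2x-y$, and multiplies the two signs. To measure $R_2$, Bob measures and announces $y$, and Alice measures $r_2$ and the reflection $x\mapsto2y-x$. These reflections are real symmetric matrices, so $R_i^\Gamma=R_i$. This proves (i).

We next show that an alternating word $w$ in $R_1,R_2$, of length $t$ with $2\le t\le2\kappa-1$, satisfies
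\begin{equation}
\|w^\Gamma\|_1\le3^{-\ell/2}D.
\label{eq:word}
\end{equation}
Write $x_i=(1-i)x+iy$. The corresponding word in $\Sigma_1,\Sigma_2$ is $\Sigma=\sum_{x,y}|x_i,x_j\rangle\langle x,y|$, where $(i,j)$ is at distance $t$ from $(0,1)$ in the sequence
\[
\dots,(-2,-3),\ (-2,-1),\ (0,-1),\ (0,1),\ (2,1),\ (2,3),\ (4,3),\dots
\]
Thus $\max\{|1-i|,|j|\}$ is the odd member of $\{t,t+1\}$. It is at least~3 and it divides $\nu$. In
\[
\Sigma^\Gamma=\sum_{x,y}|x_i,y\rangle\langle x,x_j|
\]
there are $|\mathbb G|\,|(1-i)\mathbb G|$ distinct kets and $|\mathbb G|\,|j\mathbb G|$ distinct bras. Its rank is therefore at most $3^{-\ell}|\mathbb G|^2$. Its Hilbert--Schmidt norm is $|\mathbb G|$, so $\|\Sigma^\Gamma\|_1\le3^{-\ell/2}|\mathbb G|^2$. Alice's extra register contributes a factor $4\kappa$, which gives \eqref{eq:word}.

Let $w_0=\one$, and set $w_{i+1}=aR_1w_i$ for even $i$ and $w_{i+1}=bR_2w_i$ for odd $i$. Define
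\[
\tau_{ab}=\frac1{2\kappa D}\Bigl(\sum_{i=0}^{2\kappa-1}w_i\Bigr)\Bigl(\sum_{i=0}^{2\kappa-1}w_i\Bigr)^\dagger.
\]
This operator is positive, and $\|\tau_{ab}\|_*\le2\kappa$. Up to a sign, $w_iw_j^\dagger$ is an alternating word of length $|i-j|$. The terms with $|i-j|\le1$ add up to $2\kappa\one+2\kappa aR_1+(2\kappa-2)bR_2$, and hence contribute $\tau^0_{ab}$. There are fewer than $4\kappa^2$ other terms, so \eqref{eq:word} gives (iii). The tracelessness of the words gives $\Tr\tau_{ab}=1$ and (ii).
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:quantum}]
{\em The states.} Take the complete $N$-partite graph with $2m$ vertices in each class, and orient its edge set $\mathcal E$ arbitrarily. On each edge $e$, place a uniform sign $a_e$ at the tail, a uniform sign $b_e$ at the head, and a cell in the state $\tau_{a_eb_e}$. All the signs are independent. For a vertex $x$, let $s(x)$ be the product of the signs placed at $x$. These products are independent and uniform. Grouping them by classes gives $s=(s_1,\dots,s_N)$, with $s_k\in\{\pm1\}^{2m}$. Define
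\[
\mu(s)=\E\Bigl[\bigotimes_e\tau_{a_eb_e}\Bigm|s\Bigr],\qquad
\mu^0(s)=\E\Bigl[\bigotimes_e\tau^0_{a_eb_e}\Bigm|s\Bigr].
\]
Let $\Phi_\sigma$, $\sigma\in\{\pm1\}^{2m}$, be the projections onto the Bell basis of $m$ pairs of qubits. With $s$ and $\sigma$ uniform, define the states
\[
\rho_k=\E_s[\Phi_{s_k}\otimes\mu(s)],\qquad
\omega=\E_\sigma[\Phi_\sigma\otimes\mu(\sigma,\dots,\sigma)].
\]
Define $\rho_k^0$ and $\omega^0$ by the same formulas, with $\mu^0$ in place of $\mu$.

{\em Distillation with the label.} Alice announces $k$. Each edge has at most one endpoint in class $k$. The parties can therefore read all the signs placed at that class, by measuring $R_1$ or $R_2$ on the appropriate cells. There are at most $4m^2N$ readings, and each is wrong with probability at most $1/(2\kappa)$. So they learn $s_k$ with error probability $\xi\le2m^2N/\kappa$.

After Bob's Pauli correction, the $m$ pairs are in a Bell-diagonal state of entropy at most $h(\xi)+2m\xi$. Fix $\kappa$, depending only on $m$ and $N$, so that this is at most~1. The hashing inequality $\ED\ge H(B)-H(AB)$ of \cite{DW} gives $\ED(\hat\rho)\ge m-1$.

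{\em An exact identity.} For a set $\mathcal U$ of vertices, the corresponding Fourier coefficient of $\mu^0$ is
\[
\E\Bigl[\prod_{x\in\mathcal U}s(x)\bigotimes_e\tau^0_{a_eb_e}\Bigr],
\]
and it factors over the edges. If $\mathcal U$ meets two classes, it contains both endpoints of some edge. The factor of that edge is $\E[ab\,\tau^0_{ab}]$, which vanishes by \eqref{eq:tau0}. The coefficient of the empty set is the maximally mixed state $\pi_{\mathcal E}$ of the cells. Therefore
\[
\mu^0(s)=\pi_{\mathcal E}+\sum_{k=1}^Ng_k(s_k)
\]
for some operator-valued functions $g_k$ of mean zero. It follows that $\rho_k^0=\pi+\E_\sigma[\Phi_\sigma\otimes g_k(\sigma)]$, and hence
\begin{equation}
\omega^0=\sum_{k=1}^N\rho_k^0-(N-1)\pi.
\label{eq:identity}
\end{equation}
Set $\tilde\omega=\sum_k\rho_k-(N-1)\pi$. Then $\rho=(1-p)\pi+p\tilde\omega$, with $p=1/N$.

{\em Norm estimates.} In $\rho_k^0$, average first over the signs placed outside class $k$. Each cell becomes one of
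\[
\frac{\one}D,\qquad\frac{\one+aR_1}D,\qquad\frac{\one+(1-1/\kappa)bR_2}D.
\]
These are states, and they are invariant under $\Gamma$. Since $0\le\Phi_\sigma\le\one$ and $\|\Phi_\sigma^\Gamma\|_1=2^m$, we obtain
\[
0\le\rho_k^0\le\one\otimes\pi_{\mathcal E}=4^m\pi,\qquad\|(\rho_k^0)^\Gamma\|_1\le2^m.
\]
Thus, by \eqref{eq:identity},
\begin{equation}
\|(\omega^0)^\Gamma\|_1\le N2^{m+1},\qquad\|\omega^0\|_*\le N4^m.
\label{eq:L}
\end{equation}
By Lemma~\ref{lem:cell}(iii) and \eqref{eq:L}, the norms $\|\omega\|_*$, $\|\tilde\omega\|_*$ and $\|\omega^0\|_*$ are at most $C=2N4^m(2\kappa)^{|\mathcal E|}$. This constant does not depend on $\ell$.

Now replace $\tau$ by $\tau^0$ one cell at a time. Using \eqref{eq:norms}, \eqref{eq:identity} and $\|\tau^0_{ab}\|_*\le3\le2\kappa$, we get
\[
\|(\omega-\omega^0)^\Gamma\|_1,\ \|(\tilde\omega-\omega^0)^\Gamma\|_1
\le N2^m|\mathcal E|(2\kappa)^{|\mathcal E|}\,3^{-\ell/2}.
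\]
The right side tends to zero as $\ell\to\infty$. For large $\ell$, both parts of Lemma~\ref{lem:converse} therefore apply, with the respective values of $L$ in \eqref{eq:L} and with $r$ equal to the respective bounds in \eqref{eq:quantum}.
\end{IEEEproof}

\begin{corollary}
\label{cor:lock}
Each of $\Cs$, $\ED$ and $\KD$ is lockable, and the discarded system can be a single classical bit.
\end{corollary}

\begin{IEEEproof}
For $N=2$, Theorems~\ref{thm:classical} and~\ref{thm:quantum} give drops of at least $m/2-6$ in $\Cs$ and $(m-5)/2$ in $\ED$. For $N=4$, discarding the two bits of the label lowers $\KD$ by at least $m/2-7/4$. If they are discarded one after the other, one of the two steps loses at least $m/4-1$.
\end{IEEEproof}

\section{Examples}
\label{sec:examples}

\begin{example}[Numerical values]
For $N=2$ and $m=1000$, the loss of one bit lowers the secret-key capacity from 1000 to between 500 and 506. It lowers the distillable entanglement from at least 999 to at most 501.5. For $N=m=2^{20}$, the loss of 20 bits lowers all three rates from more than a million to $\Cs\le26$, $\ED<1.001$ and $\KD<2.001$.
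\end{example}

\begin{example}[A label of vanishing entropy]
\label{ex:dilute}
Take $N=m$ in either theorem. Supply the source with probability $\varepsilon=m^{-1/2}$. Otherwise, give every party an erasure symbol and set $K=1$. Among $n$ copies, about $\varepsilon n$ are not erased, and their positions are known to all. Conversely, about $\varepsilon n$ original copies and public coins simulate $n$ new copies. Each rate is therefore multiplied by $\varepsilon$.

As $m\to\infty$, the entropy of the label satisfies $H(K)\le h(\varepsilon)+\varepsilon\log m\to0$. With the label, the rates are at least $(m-1)/\sqrt m\to\infty$. Without it, they are at most $(\log m+6)/\sqrt m\to0$.
\end{example}

\begin{example}[Continuity bounds]
\label{ex:cont}
Consider two laws of $(K,X,Y,Z)$, with $K$ binary, that have the same marginal on $(X,Y,Z)$ and total variation distance at most $\varepsilon\le\frac12$. Since
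\[
I(XK;Y|Z)=I(X;Y|Z)+H(K|XZ)-H(K|XYZ),
\]
the bound in \cite{AS} shows that their conditional mutual informations differ by at most $2h(\varepsilon)$, for any alphabets of $X,Y,Z$.

No such bound holds for the secret-key capacity. In Theorem~\ref{thm:classical} with $N=2$, give Alice a copy of the label that is flipped with probability $\theta$. The capacity is $m$ at $\theta=0$, and at most $m/2+6$ at $\theta=\frac12$. Divide $[0,\frac12]$ into $t=\lceil1/(2\varepsilon)\rceil$ equal intervals. The endpoints of one of them give two laws whose local and total variation distances are at most $\varepsilon$, and whose capacities differ by at least $(m/2-6)/t$. This is unbounded in $m$. By Corollary~\ref{cor:lock}, the same argument applies to $\ED$ and $\KD$.
\end{example}

\section{Summary and Outlook}
\label{sec:summary}

This paper asked whether the rule that a label is worth at most its entropy, which underlies the coupling bounds in \cite{Sason}, extends to rates with two-way public communication. The answer is negative in the following senses:
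\begin{enumerate}
\item The secret-key capacity of discrete random variables is lockable, even by a bit that Eve knows and that is independent of the observations of Alice and Bob (Theorem~\ref{thm:classical}).
\item The two-way distillable entanglement and distillable key are lockable (Theorem~\ref{thm:quantum} and Corollary~\ref{cor:lock}).
\item A label of vanishing entropy can separate a vanishing rate from an unbounded one (Example~\ref{ex:dilute}). None of the three rates has a continuity bound that depends only on the distance and on the size of the modified register (Example~\ref{ex:cont}).
\end{enumerate}

Two questions are left open. In our constructions with $N=2$, one bit removes about half of the rate. We do not know whether a single bit can remove almost all of a large rate. Also, the logarithms of our alphabet sizes and dimensions are much larger than $m$, so our results are compatible with continuity bounds that scale with the size of the whole system. Such a bound holds for $\ED$ \cite{SS}, and we do not know whether one holds for $\Cs$ or $\KD$.

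\end{document}
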